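\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs,cite}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Nr}{N_{\mathrm{rep}}}
\newcommand{\Nc}{N_{\mathrm{code}}}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{definition}{Definition}
\allowdisplaybreaks

\begin{document}
\title{Optimal Storage Allocations for All Large Budgets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A data object of unit size is coded over $n$ storage nodes with a total budget $T$, and a data collector reads $r$ nodes chosen uniformly at random. Leong, Dimakis, and Ho conjectured that the recovery probability is always maximized by a symmetric allocation. The same statement is known in search theory as the Kikuta--Ruckle conjecture. We prove it for all $n$ and $r$ once $T$ exceeds an absolute constant, and hence for every budget once $n/r$ exceeds an absolute constant. In this range the problem is solved exactly. If $T<n/r$, it is optimal either to replicate the object on $\lfloor T\rfloor$ nodes or to spread the budget evenly over $\lfloor rT\rfloor$ nodes, and every optimal allocation has the same recovery sets as one of these two. The proof uses an exponential tilting formula for infinitely divisible sums, followed by two combinatorial arguments that account for the rounding.
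\end{abstract}

\section{Introduction}

\IEEEPARstart{S}{uppose} that a data object of unit size has to be kept on $n$ storage nodes, and that at most $T$ units of storage may be spent on it. Node $i$ is given $x_i\ge0$ units of coded data. With a good code, the object can be rebuilt from a set $S$ of nodes exactly when
\[
x(S)\triangleq\sum_{i\in S}x_i\ge1 .
\]
The set $S$ is random, and the allocation $x$ must be fixed before $S$ is known. Leong, Dimakis, and Ho \cite{LDH} asked which allocation makes recovery most likely. Their results suggest replicating the object when storage is scarce, and coding it over many nodes when storage is plentiful. We show that in their fixed-size access model this advice is exactly right for every large budget, and we locate the point at which one strategy gives way to the other.

\subsection{Access to a Random Fixed-Size Subset of Nodes}

Let $S$ be a uniformly random $r$-subset of the nodes. An allocation is \emph{symmetric} if its nonzero entries are equal. The following conjecture is stated in \cite{LDH}. It also arises in accumulation games, where it is named after Kikuta and Ruckle \cite{KR,AFK,Csoka}.

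\begin{conjecture}
For all $n$, $r$, and $T$, some optimal allocation is symmetric.
\end{conjecture}

\textit{\textbf{Our Contribution}}:
We prove the conjecture whenever $T\ge T_0$, and also whenever $n\ge Cr$. The constants $T_0$ and $C$ are absolute. The budget is an arbitrary real number, and $r$ may be arbitrarily large compared with it. We determine the optimal recovery probability and all optimal families of recovery sets. Our constants are not explicit, and we do not settle the case in which both $T$ and $n/r$ are bounded.

\textit{\textbf{Related Work}}:
Sardari \textit{et al.}~\cite{Sardari} approximated the problem by sampling with replacement. Alon \textit{et al.}~\cite{Alon} observed that it asks for the largest $r$-uniform hypergraph with fractional matching number at most $T$. Results on the Erd\H{o}s matching conjecture therefore apply. They show that replication is optimal when $n$ is at least about $2rT$ \cite{Frankl}, or about $\frac53rT$ for large $T$ \cite{FK}.

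For each \emph{fixed} $r$, Cao, Liu, and Zhang \cite{CLZ} went much further, and Chi, Sun, and Wang \cite{CSW} then proved the matching conjecture for all matching numbers beyond a threshold depending on $r$. For fixed $r$, their work gives the optimal recovery probability up to $o(1)$ as $n\to\infty$. Wen and Lv \cite{WL} solved the storage problem exactly for $n\ge4r$ and $T\ge\frac{n-1}{r}$, and for $n\le\frac43r$, as a consequence of their proof of the Manickam--Mikl\'os--Singhi conjecture.

Bounds on the matching number cannot solve the storage problem, because they see only $\lfloor T\rfloor$. Replication takes over from coding when $n-rT$ is about $T/2$. If $r$ is much larger than $T$, this typically happens while $n<r(\lfloor T\rfloor+1)$, where the matching condition is vacuous.

\subsection{The Limiting Allocation Problem}

When $r$ and $T$ both grow, the amount of data accessed converges, after centering and scaling, to an infinitely divisible random variable. To obtain a result that is uniform in $r$, we must find all maximizers in this limit.

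\textit{\textbf{Our Contribution}}:
We express the recovery probability as an integral along an exponential tilt. The formula gives bounds that are tight for replication and for coding, and we use it to show that there are no other maximizers.

\textit{\textbf{Related Work}}:
Chi, Sun, and Wang \cite{CSW} solved the problem for a fixed number of i.i.d.\ summands, confirming a conjecture from \cite{LMS}. We use their theorem, which gives the limiting value but does not identify the limiting maximizers. We also borrow three ideas from their proof: working at the transition point, separating the empty nodes and applying Markov's inequality to the rest, and using first-order optimality conditions. The use of the conditional mean on the failure event comes from Ling's proof of Samuels' conjecture \cite{Ling}, as refined by Han and Nie \cite{HN}. Our tilt can be viewed as a continuous version of their deletion procedure.

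\subsection{Other Related Work}

We use H\'ajek's coupling \cite{Hajek}, a scale introduced by Klass \cite{Klass}, and a small-deviation bound in the style of Feige \cite{Feige}. Averaging over random partitions is a classical tool in matching problems \cite{Kleitman,Frankl}. Exchange identities and spectral bounds on disjoint pairs were applied to nonnegative sums in \cite{WL}.

The next three sections state the results, and all proofs are given in the appendix. Table~\ref{tbl} lists the notation. A \emph{sample} always means a uniform sample without replacement.

\begin{table}[h]
\caption{Notation}\label{tbl}
\centering
\begin{tabular}{cl}
\toprule
Symbol & Definition\\
\midrule
$n$, $r$, $T$ & number of nodes, number of nodes accessed, budget ($T\ge1$)\\
$k$, $m$ & $\lfloor T\rfloor$ and $\lfloor rT\rfloor$\\
$\cS(x)$ & family of successful $r$-sets, i.e., those with $x(S)\ge1$\\
$\Nr$, $\Nc$ & $\binom nr-\binom{n-k}r$ and $\binom mr$\\
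$u^+$, $u^-$ & $\max(u,0)$ and $\max(-u,0)$\\
$\varrho(y)$ & $\min(y^2,|y|)$\\
$c$ & $\ln\frac{e}{e-1}=0.45867\ldots$\\
\bottomrule
\end{tabular}
\end{table}

\section{Access to a Random Fixed-Size Subset of Nodes}

The optimization problem is
\[
\mathbf{\Pi}(n,r,T):\qquad\text{maximize }|\cS(x)|\quad\text{subject to}\quad\sum_{i=1}^nx_i\le T,\quad x_i\ge0 .
\]
If $T\ge n/r$, equal shares make every $r$-set successful, so assume that $T<n/r$. Spreading the budget evenly over $k$ nodes gives a \emph{replication family}, which consists of the $\Nr$ sets that meet a fixed $k$-set. Spreading it evenly over $m$ nodes gives a \emph{coding family}, which consists of the $\Nc$ sets inside a fixed $m$-set.

\begin{theorem}\label{thm:main}
There is an absolute constant $T_0$ such that, whenever $T_0\le T<n/r$, every feasible allocation satisfies
\begin{equation}\label{eq:main}
|\cS(x)|\le\max\left\{\binom nr-\binom{n-\lfloor T\rfloor}{r},\ \binom{\lfloor rT\rfloor}{r}\right\}.
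\end{equation}
Equality is possible only if $\cS(x)$ is a replication family or a coding family.
\end{theorem}

\begin{corollary}\label{cor:main}
There is an absolute constant $C$ such that, if $n\ge Cr$, then a symmetric optimal allocation exists for every budget, and \eqref{eq:main} holds for all $1\le T<n/r$.
\end{corollary}

By linear programming duality, the right side of \eqref{eq:main} is then also the maximum number of edges in an $r$-uniform hypergraph on $n$ vertices with fractional matching number at most $T$. Some restriction on the parameters is needed for \eqref{eq:main}. In the example $(n,r,T)=(14,5,\frac83)$ of \cite{LDH}, using eight nodes gives $1316$ successful sets, whereas $\Nr=1210$ and $\Nc=1287$.

Apart from classical tools, we rely on the following three results.

\begin{fact}[\cite{CSW}]\label{f:csw}
Let $X_1,\dots,X_t$ be i.i.d.\ and nonnegative, with mean at most $\beta\le1/t$. Then
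\[
\PP[X_1+\dots+X_t\ge1]\le\max\{1-(1-\beta)^t,(t\beta)^t\}.
\]
If $t\ge2$ and $\beta\in(0,1/t)$ makes the two terms equal, then the only laws attaining the bound are $(1-\beta)\delta_0+\beta\delta_1$ and $(1-t\beta)\delta_0+t\beta\delta_{1/t}$.
\end{fact}

\begin{fact}[\cite{WL,FC}]\label{f:mms}
If $s\ge4r$ real numbers have a nonnegative sum, then so does at least a fraction $r/s$ of their $r$-subsets.
\end{fact}

\begin{fact}[\cite{Frankl}]\label{f:frankl}
If $n\ge(2k+1)r-k$, then a family of $r$-subsets of an $n$-set with no $k+1$ pairwise disjoint members has at most $\binom nr-\binom{n-k}r$ members.
\end{fact}

\subsection{Reduction to the Transition Point}

It is never necessary to use more than $m$ nodes.

\begin{lemma}\label{lem:support}
For every feasible $x$ there is a feasible $x'\in[0,1]^n$ with at most $m$ nonzero entries and $\cS(x')\supseteq\cS(x)$.
\end{lemma}

Fix $r\ge2$ and $T\ge4$. The count $\Nr$ increases with $n$, while $\Nc$ does not depend on $n$. Let $n_1>m$ be the least $n$ for which $\Nr\ge\Nc$.

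\begin{lemma}\label{lem:two}
If the conclusions of Theorem~\ref{thm:main} hold for $n=n_1-1$ and for $n=n_1$, then they hold for all $n>rT$.
\end{lemma}

Let $c_r$ be the positive solution of $(1+\frac tr)^r-(1+\frac{t-1}r)^r=1$. When $r\to\infty$, read $c_r$ as $c$, and read $(1+c_r/r)^{-r}$ as $e^{-c}=1-1/e$.

\begin{lemma}\label{lem:cross}
We have $\frac13<c_r\le\frac12$. If $T\to\infty$ and $r$ is constant or tends to infinity, then
\[
n_1=rT+(c_r+o(1))T .
\]
For $n\in\{n_1-1,n_1\}$, both $\Nr/\binom nr$ and $\Nc/\binom nr$ tend to $(1+c_r/r)^{-r}$.
\end{lemma}

Thus, for large $T$, coding is strictly better than replication exactly when $n<n_1$. It remains to study sequences of the following kind.

\begin{definition}
A \emph{critical sequence} is a sequence of instances in which $T\to\infty$, $r\ge2$ is constant or tends to infinity, and $n\in\{n_1-1,n_1\}$. Each instance comes with a feasible $x\in[0,1]^n$ that vanishes outside a set $M$ of $m$ nodes and satisfies $|\cS(x)|\ge\max\{\Nr,\Nc\}$.
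\end{definition}

\section{The Limiting Allocation Problem}

\subsection{Limits of Sample Sums}

Let $Y$ be the sum of a sample of size $t$ from real numbers $y_1,\dots,y_N$. Treating the values with $|y_i|>1$ by their first moment and the others by their variance gives
\begin{equation}\label{eq:L1}
\EE|Y-\EE Y|\le2\varepsilon+\sqrt\varepsilon,\qquad\text{where }\varepsilon=\frac tN\sum_i\varrho(y_i).
\end{equation}

Call a random variable $Y$ \emph{admissible} if it is infinitely divisible, has a finite mean $-d\le0$, and has a L\'evy measure $\nu$ carried by $[-1,\infty)$. We write $\tau^2$ for its Gaussian variance (see \cite{Sato}).

\begin{lemma}\label{lem:limit}
Consider a sequence of populations $y_1,\dots,y_N\ge-1$ and sample sizes $t\to\infty$ with $t/N\to0$. Put $\hat\nu=\frac tN\sum_i\delta_{y_i}$. Suppose that $\int\varrho\dd\hat\nu$ is bounded and $\int y\dd\hat\nu\to-d_0\le0$. Then, along a subsequence, $\varrho\hat\nu$ converges weakly on $[-1,\infty]$ to a measure $\tau^2\delta_0+\varrho\nu+\kappa\delta_\infty$. The sample sum converges in law to the admissible variable with parameters $\tau^2$, $\nu$, and $d=d_0+\kappa$.
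\end{lemma}

For nonnegative numbers $v_1,\dots,v_N$ with mean $a$, define their \emph{scale} for sample size $t$ as the least $\lambda\ge a$ with $\frac tN\sum_i\varrho\big(\frac{v_i-a}\lambda\big)\le1$. If $a=0$, put $\lambda=0$. We always have $\lambda\le2ta$, and by \eqref{eq:L1} the sample sum $V$ satisfies $\EE|V-ta|\le3\lambda$.

\begin{lemma}\label{lem:small}
There is an absolute constant $\eta\in(0,1)$ such that $\PP[V\le ta+\frac a{10}-\eta\lambda]\ge\eta$ whenever $1\le t\le\eta N$.
\end{lemma}

\subsection{A Tilting Formula}

Let $Y$ be admissible with $F\triangleq\PP[Y<0]>0$. For $s\ge0$, put
\[
h=\EE[-Y\mid Y<0],\qquad\Phi(s)=\EE[e^{-sY};Y<0],
\]
\[
\Lambda(s)=\ln\EE e^{-sY}=ds+\tfrac12\tau^2s^2+\int(e^{-sy}-1+sy)\,\nu(\mathrm dy).
\]
Let $E_y$ be the event that exactly one of $Y$ and $Y+y$ is negative, and let $Q_-=\int_{y<0}|y|\,\PP[E_y]\,\nu(\mathrm dy)$. If $\tau>0$, let $f$ be the continuous density of $Y$. If $\tau=0$, the term $\tau^2f(0)$ below is zero.

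\begin{lemma}\label{lem:tilt}
The function $Q=\Phi'-\Lambda'\Phi$ satisfies
\begin{gather}
1-F=\int_0^\infty Qe^{-\Lambda}\dd s,\qquad
-\ln F=\int_0^\infty\frac Q\Phi\dd s\le\frac1F\int_0^\infty Qe^{-hs}\dd s,\label{eq:int}\\
Q(0)=F(h-d)=\tau^2f(0)+\int|y|\,\PP[E_y]\,\nu(\mathrm dy),\label{eq:Q0}\\
0\le Q(s)\le Q(0)+\int_{y<0}|y|\,(e^{s|y|}-1)\,\PP[E_y]\,\nu(\mathrm dy).\label{eq:Qs}
\end{gather}
If $Y$ has finite variance $\sigma^2$, then also
\begin{equation}\label{eq:var}
h(h-d)\le\sigma^2+Q_-/F .
\end{equation}
\end{lemma}

\subsection{The Two Limiting Maximizers}

Part (a) of the next theorem corresponds to replication, and part (b) to coding. In (b), the atom of $\nu$ at $-1$ represents the empty nodes.

\begin{theorem}\label{thm:limit}
Let $Y$ be admissible with $\PP[Y\ge0]\ge1-1/e$.
\begin{enumerate}
\item[(a)] If $\nu$ is carried by $(0,\infty)$ and $Y$ is not identically zero, then $\tau=d=0$ and $\nu=\delta_h$ for some $h>0$.
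\item[(b)] If $d\ge c$ and $\nu(\{-1\})\ge c$, then $\tau=0$, $d=c$, and $\nu=c\,\delta_{-1}$.
\end{enumerate}
\end{theorem}

\section{Exact Optimality of Minimal and Maximal Spreading}

Fix $\delta=\eta/12$, with $\eta$ as in Lemma~\ref{lem:small}.

\begin{definition}
A critical sequence is \emph{near coding} if $\frac rm\sum_{i\in M}\varrho(rx_i-1)\to0$.

It is \emph{near replication} if, for some $b_0=(1+o(1))T$, the set $B_0$ of the $b_0$ fullest nodes has the following property. Let $a$ be the mean of $x$ outside $B_0$, let $\lambda$ be the scale of those values for sample size $r-1$, and let $\zeta=1-ra$. Then $\zeta>0$, $\lambda=o(\zeta)$, and
\[
x_i-a\ge(1-2\delta)\zeta\quad(i\in B_0),\qquad x_i-a\le(1-\delta/2)\zeta\quad(i\notin B_0).
\]
\end{definition}

The second notion allows $\zeta\to0$. This covers allocations in which a thin, even layer of data supplies nearly the whole object, and the nodes of $B_0$ supply the remainder.

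\begin{lemma}\label{lem:dich}
Every critical sequence has a subsequence that is near coding or near replication.
\end{lemma}

The last two results turn this approximate description into an exact one. They are where the rounding in $\lfloor rT\rfloor$ and $\lfloor T\rfloor$ is used.

\begin{proposition}\label{prop:code}
In a critical sequence that is near coding, $\cS(x)$ is eventually a coding family.
\end{proposition}

\begin{proposition}\label{prop:rep}
In a critical sequence that is near replication, $\cS(x)$ is eventually a replication family.
\end{proposition}

\section{Conclusion and Future Work}

We have solved the fixed-size access problem for every budget beyond an absolute constant, uniformly in the number of nodes accessed. Only two strategies are ever needed, and both are symmetric. Intermediate amounts of spreading can beat both of them only when $T$ and $n/r$ are bounded.

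That bounded range remains open in general. Its solution would have to account for the intermediate symmetric allocations, such as the eight-node example above. An explicit value of $T_0$ would also be of interest. It requires quantitative versions of Theorem~\ref{thm:limit} and of the equality case of Fact~\ref{f:csw}.

\appendix[Proofs of Theorems]

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
The case $r=1$ is immediate. Suppose that there are counterexamples with $r\ge2$ and $T\to\infty$. By Lemma~\ref{lem:two} we may take $n\in\{n_1-1,n_1\}$. Replacing $x$ by the allocation of Lemma~\ref{lem:support} keeps it a counterexample. Passing to a subsequence, we obtain a critical sequence in which $\cS(x)$ is never a replication family or a coding family. This contradicts Lemma~\ref{lem:dich} and Propositions~\ref{prop:code} and~\ref{prop:rep}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:main}]
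Take $C=2T_0+1$. Budgets $T\ge n/r$ are trivial, and budgets $T_0\le T<n/r$ are covered by Theorem~\ref{thm:main}. If $T<T_0$, then $n\ge(2k+1)r$. Since $k+1$ disjoint successful sets would exceed the budget, Fact~\ref{f:frankl} shows that replication is optimal.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:support}]
Let $x'$ be a minimum fractional vertex cover of $\cS(x)$. Its entries are at most $1$, and its total $T'$ is at most $T$. By duality there is a fractional matching of size $T'$. By complementary slackness, this matching puts load $1$ on every node with $x_i'>0$. The total load is $rT'$, so there are at most $m$ such nodes.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:two}]
If $n<n_1-1$, add empty nodes until there are $n_1-1$. This loses no successful set, and at $n_1-1$ only coding families attain the bound.

For $n>n_1$ we use induction on $n$. By Lemma~\ref{lem:support}, we may assume that some node is empty. By induction, the unsuccessful $r$-sets avoiding that node number at least $\binom ur$, where $u=n-1-k\ge r$. By the Kruskal--Katona theorem, they have at least $\binom u{r-1}$ subsets of size $r-1$, with equality only if they are exactly the $r$-subsets of a $u$-set \cite{Keevash}. Each such subset forms an unsuccessful $r$-set together with the empty node. So there are at least $\binom ur+\binom u{r-1}=\binom{n-k}r$ unsuccessful sets, and equality forces a replication family.
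\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:cross}]
The function
\[
g_r(t)=\Big(1+\frac tr\Big)^r-\Big(1+\frac{t-1}r\Big)^r=\int_{t-1}^t\Big(1+\frac ur\Big)^{r-1}\dd u
\]
is strictly increasing for $t\ge0$, and $g_r(\frac12)\ge1$ by Jensen's inequality. Also $g_r(\frac13)\le\int_{-2/3}^{1/3}e^{\theta u}\dd u$ with $\theta=1-1/r$. This integral is convex in $\theta$, equals $1$ at $\theta=0$, and is below $0.9$ at $\theta=1$. Hence $\frac13<c_r\le\frac12$.

Let $n=m+(t+o(1))T$ with $t\ge0$ fixed. We have
\[
\frac{\Nc}{\binom nr}=\prod_{i=0}^{n-m-1}\Big(1-\frac r{n-i}\Big),\qquad
1-\frac{\Nr}{\binom nr}=\prod_{i=0}^{k-1}\Big(1-\frac r{n-i}\Big).
\]
For constant $r$ these tend to $(1+t/r)^{-r}$ and $(1-\frac1{r+t})^r$. For $r\to\infty$ they tend to $e^{-t}$ and $e^{-1}$. Thus $\Nr/\Nc$ tends to $g_r(t)$ or to $e^t-e^{t-1}$. The claims follow because $\Nr/\Nc$ increases with $n$.
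\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:limit}]
The subsequence exists by compactness. Let $p=t/N$. First select each index independently with probability $p$. The logarithm of the characteristic function of the resulting sum is
\[
\mathrm i\theta\int y\dd\hat\nu+\int(e^{\mathrm i\theta y}-1-\mathrm i\theta y)\dd\hat\nu+O_\theta(p).
\]
The function $(e^{\mathrm i\theta y}-1-\mathrm i\theta y)/\varrho(y)$ is continuous on $[-1,\infty]$, with value $-\theta^2/2$ at $0$ and $-\mathrm i\theta$ at $\infty$. So this sum has the stated limit.

Following H\'ajek \cite{Hajek}, realize the independent selection and the sample of size $t$ as initial segments of one random ordering. The two sums differ by the sum of a sample of size $|K-t|$, where $K$ is binomial with parameters $N$ and $p$. Since $|K-t|/t\to0$ in probability, \eqref{eq:L1} shows that the difference tends to zero in probability.
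\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:small}]
Suppose that there are counterexamples with $\eta\to0$. Then $a>0$. If $t$ is bounded along a subsequence, then eventually $\eta\lambda\le a/20$. Markov's inequality gives $\PP[V>ta+a/20]\le t/(t+1/20)$, a contradiction.

So $t\to\infty$, and we may assume that $a/\lambda\to\alpha\in[0,1]$. Apply Lemma~\ref{lem:limit} to the values $(v_i-a)/\lambda$. The limit $Y$ satisfies $\PP[Y<\alpha/10]=0$ and $\EE Y\le0$. Hence $\alpha=0$ and $Y\equiv0$, so $\tau$, $\nu$, and $\kappa$ all vanish. But $\alpha=0$ implies that eventually $\lambda>a$, and then $\int\varrho\dd\hat\nu=1$. This is a contradiction.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:tilt}]
Let $\PP_s$ have density $e^{-sY-\Lambda(s)}$ with respect to $\PP$, and let $F(s)=\PP_s[Y<0]=\Phi(s)e^{-\Lambda(s)}$. Then $F'=Qe^{-\Lambda}$ and $(\ln F)'=Q/\Phi$. Also $F(s)\to1$ as $s\to\infty$, because $\Phi(s)\to\infty$ while $\EE[e^{-sY};Y\ge0]\le1$. This gives the two identities in \eqref{eq:int}. The inequality follows from $Q\ge0$, shown next, and Jensen's inequality $\Phi(s)\ge Fe^{hs}$.

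Under $\PP_s$, the variable $Y$ is infinitely divisible with Gaussian variance $\tau^2$ and L\'evy measure $e^{-sy}\nu(\mathrm dy)$. Moreover, $F'(s)$ is the covariance of $-Y$ and the indicator of $\{Y<0\}$. Split $Y$ into its Gaussian part, its compensated jumps of size at most $\varepsilon$, and its larger jumps. The middle part contributes $o(1)$ to the covariance as $\varepsilon\to0$. For the other two, use Gaussian integration by parts and the Mecke formula for Poisson processes. Multiplying by $e^{\Lambda(s)}$, we obtain
\[
Q(s)=\tau^2f(0)+\int|y|\,\EE\big[e^{-s(Y+y)};E_y\big]\,\nu(\mathrm dy).
\]
On $E_y$ we have $Y+y\ge0$ if $y>0$, and $Y+y\ge-|y|$ if $y<0$. This proves \eqref{eq:Q0} and \eqref{eq:Qs}.

Since $|y|\le1$ for the negative jumps, \eqref{eq:Qs} gives $Q'(0)\le Q_-$. On the other hand,
\[
Q'(0)=\Phi''(0)-d\,\Phi'(0)-\sigma^2\Phi(0)\ge F(h^2-dh-\sigma^2).
\]
This proves \eqref{eq:var}.
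\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:limit}(a)]
Since $Y\not\equiv0$ and $\EE Y\le0$, we have $0<F\le1/e$. By \eqref{eq:int}--\eqref{eq:Qs},
\[
1\le-\ln F\le(h-d)/h\le1 .
\]
Equality holds throughout. So $F=1/e$, $d=0$, and Jensen's inequality is tight, which means that $Y=-h$ almost surely on $\{Y<0\}$. Thus $Y+h$ is nonnegative and infinitely divisible, with an atom of mass $1/e$ at zero. It is therefore compound Poisson with total rate $1$. It takes no values in $(0,h)$, so all jumps are at least $h$. Its mean is $h$, so $\nu=\delta_h$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:limit}(b)]
\emph{Step 1: $Y$ is a maximizer.} We claim that every admissible $Y'$ with mean at most $-c$ satisfies $\PP[Y'\ge0]\le1-1/e$.

Fix $0<\varepsilon<c$. The variable $Y'+\varepsilon$ is a weak limit of variables with the same mean, each consisting of a constant $b$ plus a compound Poisson sum with a finite jump measure $\nu'$ on $[-1,\infty)$. Each of these is in turn the weak limit, as $t\to\infty$, of $\sum_{i=1}^t(X_i-1)$. Here the $X_i\ge0$ are i.i.d., equal to $1+y$ with probability $\nu'(\mathrm dy)/t$ and to $1+b/t$ otherwise. The means converge as well. Applying Fact~\ref{f:csw} to $X_i/t$ gives
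\[
\PP[Y'\ge0]\le\PP[Y'+\varepsilon>0]\le\max\{1-1/e,\ e^{\varepsilon-c}\}.
\]
Letting $\varepsilon\to0$ proves the claim. So $Y$ is a maximizer in this class, and $F=1/e$.

\emph{Step 2: Optimality conditions.} Let $\omega=\PP[0\le Y<1]$ and $\varphi(y)=\PP[Y+y\ge0]-\PP[Y\ge0]$. Then $\varphi(-1)=-\omega$ and $|\varphi(y)|=\PP[E_y]$.

Let $\xi$ be a finite signed measure on $[-1,\infty)$ with bounded support away from zero, such that $\int y\dd\xi=0$ and $\nu+\varepsilon\xi\ge0$ for small $\varepsilon>0$. Replacing $\nu$ by $\nu+\varepsilon\xi$, with the mean fixed, changes $\PP[Y\ge0]$ by $\varepsilon\int\varphi\dd\xi+O(\varepsilon^2)$. Hence $\int\varphi\dd\xi\le0$.

Because $\nu(\{-1\})>0$, we may take $\xi=\delta_y+y\delta_{-1}$ for any nonzero $y\ge-1$. This gives $\varphi(y)\le\omega y$. It follows that $\omega>0$, and that $f(0)=\omega$ if $\tau>0$. We may also take $\xi=-\nu|_A-(\int_Ay\dd\nu)\delta_{-1}$ for any bounded set $A$ away from zero. This gives
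\[
\PP[E_y]=\omega|y|\quad\text{for $\nu$-almost every }y .
\]
For $y>0$ we have $\PP[E_y]\le F$, so all jumps are at most $L\triangleq F/\omega$. In particular, $Y$ has finite variance $\sigma^2$.

Put $\vartheta=\sigma^{-2}\int_{y<0}y^2\dd\nu\in(0,1]$. Then $Q(0)=\omega\sigma^2$ and $Q_-=\vartheta\omega\sigma^2$. By \eqref{eq:Q0}, $h-d=\sigma^2/L$, and then \eqref{eq:var} gives $h\le L+\vartheta$. Since $d\ge c$,
\begin{equation}\label{eq:L}
L^2+(\vartheta-c)L\ge\sigma^2 .
\end{equation}

\emph{Step 3: A lower bound on the variance.} Write $Y=Y_0-J$, where $J$ is Poisson with mean $c$ and $Y_0$ is admissible and independent of $J$. If $Y_0\equiv0$, we are done. Otherwise $F_0=\PP[Y_0<0]>0$, and we will reach a contradiction. Let $h_0$ and $d_0$ be the parameters of $Y_0$. Since $\PP[Y\ge0]=e^{-c}$,
\[
F_0=\sum_{j\ge1}\frac{c^j}{j!}\,\PP[Y_0\ge j]\le c\,\EE Y_0^+=c(F_0h_0-d_0)\le cF_0(h_0-d_0).
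\]
So $h_0\ge h_0-d_0\ge1/c$. Apply \eqref{eq:var} to $Y_0$, using $Q_-\le Q(0)$. This gives
\[
\sigma^2-c\ge(h_0-1)(h_0-d_0)\ge\frac1c\Big(\frac1c-1\Big),
\]
and therefore $\sigma>1.74$.

Let $\ell=\ell(\sigma,\vartheta)$ be the positive root of $\ell^2+(\vartheta-c)^+\ell=\sigma^2$. By \eqref{eq:L},
\[
\min(L,\sigma)\ge\ell\ge\ell(1.74,1)>1.489 .
\]

\emph{Step 4: A lower bound on $\vartheta$.} Markov's inequality gives $1-F-\omega=\PP[Y\ge1]\le\EE Y^+\le Fh-c$. Hence
\[
h\ge e-1+ec-1/L>2.29 .
\]
By \eqref{eq:Qs}, $Q(s)\le F(h-c)(1-\vartheta+\vartheta e^s)$. So the second part of \eqref{eq:int} yields
\[
1\le(h-c)\Big(\frac{1-\vartheta}h+\frac\vartheta{h-1}\Big),\qquad\text{that is,}\qquad\vartheta\ge\frac{c(h-1)}{h-c}>0.32 .
\]

\emph{Step 5: The contradiction.} Let $\Lambda_-(s)=\int_{y<0}(e^{-sy}-1+sy)\dd\nu$. By \eqref{eq:Qs},
\[
Q\le\omega(\sigma^2+\Lambda_-')\le\omega(\sigma^2-c+\Lambda').
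\]
Since $\int_0^\infty\Lambda'e^{-\Lambda}\dd s=1$, the first part of \eqref{eq:int} gives
\begin{equation}\label{eq:odds}
(e-1)L\le1+(\sigma^2-c)\int_0^\infty e^{-\Lambda}\dd s .
\end{equation}
Let $\chi(u)=e^{-u}-1+u$. The function $\chi$ is convex, $\chi(u)/u^2$ is decreasing, and $\int_0^\infty e^{-\chi}\dd u=e-1$. As all jumps are at most $L$,
\[
\Lambda(s)\ge cs+\vartheta\,\frac{\sigma^2s^2}2+(1-\vartheta)\,\frac{\sigma^2}{L^2}\chi(sL).
\]
By convexity of the exponential, $\int_0^\infty e^{-\Lambda}\dd s\le\vartheta Z_1+(1-\vartheta)Z_2$, where
\[
Z_1=\int_0^\infty e^{-cs-\sigma^2s^2/2}\dd s,\qquad Z_2=\int_0^\infty e^{-cs-\sigma^2\chi(sL)/L^2}\dd s .
\]

The quantity $1/(\sigma Z_1)$ is the standard normal hazard rate at $c/\sigma$. This hazard rate is convex \cite{Sampford}, and its tangent at zero gives $1/Z_1\ge\sqrt{2/\pi}\,\sigma+2c/\pi$.

For $Z_2$, let $K=\max(1,L/\sigma)$. The stated properties of $\chi$ give $\sigma^2\chi(sL)/L^2\ge\chi(s\sigma/K)$. Any function $0\le\psi\le1$ with integral $I$ satisfies
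\[
\int_0^\infty e^{-cs}\psi\dd s\le\frac{1-e^{-cI}}c\le\frac1{1/I+c/2}.
\]
Taking $I=(e-1)K/\sigma$, we obtain $Z_2\le K/(\frac\sigma{e-1}+\frac c2)$.

Divide \eqref{eq:odds} by $K$ and note that $L/K=\min(L,\sigma)\ge\ell$. This gives
\[
(e-1)\ell\le1+\vartheta A_1(\sigma)+(1-\vartheta)A_2(\sigma),
\]
where
\[
A_1(\sigma)=\frac{\sigma^2-c}{\sqrt{2/\pi}\,\sigma+2c/\pi},\qquad A_2(\sigma)=\frac{\sigma^2-c}{\sigma/(e-1)+c/2}.
\]
Each $A_i$ is a linear function minus a positive multiple of the reciprocal of its denominator, and so is concave. At $\sigma=1.74$, the values are below $1.53$ and $2.07$, and the slopes are below $1.35$ and $1.84$. Therefore
\begin{equation}\label{eq:last}
(e-1)\,\ell(\sigma,\vartheta)\le3.07-0.54\vartheta+(1.84-0.49\vartheta)(\sigma-1.74).
\end{equation}

On the range $\sigma\ge1.74$, $0.32\le\vartheta\le1$, we have $\partial\ell/\partial\sigma>0.988$. So the left side of \eqref{eq:last} has slope above $1.69$ in $\sigma$, and the right side has slope below $1.69$. Hence \eqref{eq:last} also holds at $\sigma=1.74$, where it reads
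\[
(e-1)\,\ell(1.74,\vartheta)+0.54\vartheta\le3.07 .
\]
The left side increases on $[0.32,c]$, where $\ell$ is constant. It decreases on $[c,1]$, where $\partial\ell/\partial\vartheta<-0.42$. It exceeds $3.16$ at $\vartheta=0.32$ and exceeds $3.09$ at $\vartheta=1$. This is a contradiction.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:dich}]
We pass to subsequences freely.

\emph{Case 1: $r$ is constant.} The empirical law of the $x_i$ converges weakly to a law on $[0,1]$ with mean at most $\beta=\lim T/n=1/(r+c_r)$. Sampling with and without replacement differ by $o(1)$ in total variation, and the success event is closed. By Lemma~\ref{lem:cross}, the limit law therefore has success probability at least $(r\beta)^r=1-(1-\beta)^r$. It is thus one of the two laws in Fact~\ref{f:csw}.

For the first law, take $B_0=\{i:x_i\ge1-\delta\}$. Then $|B_0|=(1+o(1))T$, $a\to0$, $\lambda\le2ra\to0$, and $\zeta\to1$, so the sequence is near replication. For the second law, the nodes outside $M$ account for all the mass at zero. The empirical law on $M$ then tends to $\delta_{1/r}$, so the sequence is near coding.

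\emph{Case 2: $r\to\infty$.} Put $y_i=rx_i-1\ge-1$. An $r$-set is successful exactly when $y(S)\ge0$. By Lemma~\ref{lem:cross},
\[
\EE\,y(S)\le\frac{r(rT-n)}n\to-c,\qquad\liminf\PP[y(S)\ge0]\ge1-\frac1e .
\]
Let $\Gamma$ be the least number at least $1$ with $\frac rn\sum_i\varrho(y_i/\Gamma)\le1$. By \eqref{eq:L1}, $\EE|y(S)-\EE y(S)|\le3\Gamma$. Since the success probability does not tend to zero, $\EE y(S)/\Gamma$ is bounded.

Suppose that $\Gamma$ is bounded, and apply Lemma~\ref{lem:limit} to the $y_i$. The limit has $d_0\ge c$ and $\PP[Y\ge0]\ge1-1/e$. The nodes outside $M$ give $\hat\nu$ a mass $(n-m)r/n\to c$ at $-1$, so $\nu(\{-1\})\ge c$. By Theorem~\ref{thm:limit}(b), $\tau=\kappa=0$ and $\nu=c\,\delta_{-1}$. Thus $\int\varrho\dd\hat\nu\to c$, and all of this comes from outside $M$. The sequence is near coding.

Suppose instead that $\Gamma\to\infty$, and apply Lemma~\ref{lem:limit} to the $y_i/\Gamma$. The limit has no negative jumps. It is not identically zero, because $\int\varrho\dd\hat\nu=1$. By Theorem~\ref{thm:limit}(a), $\tau=\kappa=d_0=0$ and $\nu=\delta_h$. Let $B_0=\{i:y_i\ge(1-\delta)h\Gamma\}$. Then
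\[
|B_0|=(1+o(1))\frac nr=(1+o(1))T,\qquad
\frac rn\sum_{i\notin B_0}\frac{y_i}\Gamma\to-h,\qquad
\frac rn\sum_{i\notin B_0}\varrho\Big(\frac{y_i}\Gamma\Big)\to0 .
\]
The mean of $y$ outside $B_0$ is $-\zeta$, so $r\zeta=(h+o(1))\Gamma$. In particular, $\zeta>0$ and $a\le1/r=o(\zeta)$. The identity
\[
\frac{x_i-a}\zeta=\frac{y_i}{r\zeta}+\frac1r
\]
gives the two required bounds on $x_i-a$. Together with $\varrho(u+v)\le4\varrho(u)+4\varrho(v)$, it also shows that $\frac rn\sum_{i\notin B_0}\varrho\big(\frac{x_i-a}{\varepsilon\zeta}\big)\to0$ for each fixed $\varepsilon>0$. Hence $\lambda=o(\zeta)$, and the sequence is near replication.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:code}]
Put $y_i=rx_i-1$ for $i\in M$. Then
\[
y(M)\le rT-m<1,\qquad\varepsilon\triangleq\frac rm\sum_{i\in M}\varrho(y_i)\to0 .
\]
Let $F$ be the probability that a random $r$-subset of $M$ has negative $y$-sum. Let $\alpha$ be the probability that a random $(r-1)$-subset of $M$ has $y$-sum at least $1$, that is, already holds a unit of data. Smaller random subsets of $M$ hold a unit with probability at most $\alpha$. Therefore
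\[
\Nc\le|\cS(x)|\le(1-F)\Nc+\alpha\left(\binom nr-\Nc\right).
\]
By Lemma~\ref{lem:cross}, $\binom nr/\Nc\le e^{1/2}+o(1)$, so eventually
\begin{equation}\label{eq:Fa}
F\le0.65\,\alpha .
\end{equation}
By \eqref{eq:L1}, $\alpha\to0$, and hence $F\to0$. We will show that $\alpha\le(1+o(1))F$. With \eqref{eq:Fa} this forces $\alpha=F=0$, so that $\cS(x)$ consists of exactly the $r$-subsets of $M$.

\emph{Step 1: Removing the low nodes.} Let $b$ be the number of nodes in $M$ with $y_i<-\frac14$, so that $br/m\le16\varepsilon$. Let $M'$ consist of the other $m'=m-b$ nodes of $M$, and define $F'$ and $\alpha'$ for $M'$ in the same way. Then $y(M')<1+b$. Replacing the low nodes of a sample by random unused nodes of $M'$ shows that $\alpha\le\alpha'$.

By \eqref{eq:L1}, a random $(r-1)$-subset of $M'$ has sum below $\frac14$ with probability $1-o(1)$. Counting the samples with no low node and those with exactly one, we get
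\begin{equation}\label{eq:low}
F\ge(1-o(1))\Big(F'+\frac{br}m\Big).
\end{equation}

\emph{Step 2: Failures have small deficits.} Let $S$ be a random $r$-subset of $M'$, and put $D=-y(S)$ and $G=(D-\frac12)^+$. We claim that $\EE G=o(F')$.

Since $\PP[D>0]=F'\to0$, inequality \eqref{eq:L1} gives $\EE D\le o(1)$. Choose $i\in S$ and $j\in M'\setminus S$ uniformly, and let $D'$ and $G'$ be the values after exchanging them. The pair $(D,D')$ is exchangeable, and $\EE[D-D'\mid S]=\frac{m'}{r(m'-r)}(D-\EE D)$. With $\Delta=(D-D')^+=(y_j-y_i)^+$, it follows that
\[
\big(\tfrac12-o(1)\big)\EE G\le\EE[(D-\EE D)G]=\frac{r(m'-r)}{m'}\,\EE[\Delta(G-G')]\le r\,\EE[\Delta\min(\Delta,G)].
\]
As $\Delta\le2\max(y_j^+,y_i^-)$, we have
\[
\Delta\min(\Delta,G)\le4\varrho(y_j)\big(\mathbf 1_{D>1/2}+G\big)+4(y_i^-)^2\,\mathbf 1_{D>1/2}.
\]
Conditioning on $S$ shows that the first term contributes $O(\varepsilon)(F'+\EE G)$ to $r\,\EE[\Delta\min(\Delta,G)]$.

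For the second term, condition on $i$. If $D>\frac12$, then $y(S\setminus\{i\})<-\frac14$. All but $o(m)$ nodes have $y$-value below $\frac14$, and adding such a node to an $(r-1)$-set with sum below $-\frac14$ gives a negative sum. So a random $(r-1)$-subset of $M'$ has sum below $-\frac14$ with probability $O(F')$. The same bound holds for a random $(r-1)$-subset of $M'\setminus\{i\}$. The second term therefore contributes $O(\varepsilon)F'$, which proves the claim.

Since $\lceil D^+\rceil\le\mathbf 1_{D>0}+2G$, we obtain
\begin{equation}\label{eq:ceil}
\EE D^+\le\EE\lceil D^+\rceil\le(1+o(1))F'.
\end{equation}

\emph{Step 3: Rounding in a random partition.} Let $q=\lfloor m'/r\rfloor-4$. Partition $M'$ at random into $q$ blocks of size $r$ and a leftover set, whose size lies in $[4r,5r)$. Split block $l$ at random into an $(r-1)$-set $A_l$ and a single node $e_l$, and let $D_l$ be minus the sum of the block.

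Call $l$ \emph{good} if $y(A_l)\ge1$, and let $w$ be the number of good indices, so that $\EE w=q\alpha'$. Let $P$ consist of the leftover set and the nodes $e_l$ with $l$ good, and put $D_P=-y(P)$. The sets $A_l$ with $l$ good, the blocks that are not good, and $P$ partition $M'$. Hence
\[
1+b>y(M')\ge w-\sum_lD_l^+-D_P^+ .
\]
Because $w$ and $b$ are integers,
\begin{equation}\label{eq:round}
w\le b+\sum_l\lceil D_l^+\rceil+\lceil D_P^+\rceil .
\end{equation}

We show that the last term is negligible. By Jensen's inequality, the leftover set contributes at most $5\,\EE D^+$ to $\EE D_P^+$. The nodes $e_l$ contribute at most
\[
\frac{q\alpha'}{m'-r}\sum_{i\in M'}y_i^-=O(\sqrt\varepsilon)\,q\alpha'.
\]

Next, given $A_1,\dots,A_q$, the set $P$ is a uniform subset of the remaining nodes, of a size determined by the $A_l$. So a random $r$-subset of $P$ is a uniform $r$-subset of $M'$. If $D_P>0$, apply Fact~\ref{f:mms} to the values $-y_i$ on $P$, each reduced by a small positive constant. It shows that a fraction at least $r/|P|\ge1/(5+w)$ of the $r$-subsets of $P$ have negative sum. Therefore
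\[
\PP[D_P>0]\le\PP[w>\sqrt q\,]+(5+\sqrt q)F'\le\sqrt q\,\alpha'+(5+\sqrt q)F'.
\]
As $q\to\infty$, these bounds give $\EE\lceil D_P^+\rceil=o(q\alpha'+qF')$.

Now take expectations in \eqref{eq:round}, and use \eqref{eq:ceil}, \eqref{eq:low}, and $q=(1+o(1))m/r$. We conclude that
\[
\alpha\le\alpha'\le(1+o(1))\Big(\frac{br}m+F'\Big)\le(1+o(1))F,
\]
as required.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:rep}]
We start with two general inequalities. Let $B$ be a set of $b=(1+o(1))T$ nodes, and let $R$ be the set of the other $N$ nodes. Let $\gamma$ be the probability that a random $r$-subset of $R$ is successful. For $i\in B$, let $f_i$ be the probability that $i$ together with a random $(r-1)$-subset of $R$ is unsuccessful. Then
\[
\Nr\le|\cS(x)|\le\binom nr-\binom Nr-\binom N{r-1}\sum_{i\in B}f_i+\gamma\binom Nr .
\]
We have $\binom Nr\le2T\binom N{r-1}$. Also $\binom{n-k}r-\binom Nr=(1+o(1))(b-k)\binom N{r-1}$, because $|b-k|=o(T)$. Hence
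\begin{equation}\label{eq:star}
\sum_{i\in B}f_i\le2T\gamma+(1+o(1))(b-k).
\end{equation}

Next, suppose that a set $B$ of $b$ nodes, together with $N'$ other nodes of mean $a'$, holds at most $T'$ units. Then $x(B)\le T'-N'a'$, which rearranges to
\begin{equation}\label{eq:budget}
\sum_{i\in B}\big(1-x_i-(r-1)a'\big)\ge(b-T')(1-ra')+(b+N'-rT')a'.
\end{equation}
By Lemma~\ref{lem:cross}, we may assume throughout that $n-rT\ge T/4$.

\emph{Step 1: The nodes outside $B_0$ rarely suffice.} Take $B=B_0$, and write $\gamma_0$ for $\gamma$. Put $\mu=b_0\lambda/\zeta$. We claim that
\begin{equation}\label{eq:gamma}
\gamma_0=O(\lambda^2/\zeta^2),\qquad\text{so that}\qquad T\gamma_0=o(\mu).
\end{equation}
Put $z_i=x_i-a$. An $r$-set outside $B_0$ is successful when its $z$-sum is at least $\zeta$. Write this sum as $U_1+U_2$, where $U_2$ collects the terms with $z_i>\lambda$. By the definition of the scale, $\EE U_1\le0$, $\operatorname{Var}U_1\le2\lambda^2$, and $\EE U_2\le2\lambda$.

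Success requires $U_1\ge\delta\zeta/4$ or $U_2\ge(1-\delta/4)\zeta$. Chebyshev's inequality bounds the probability of the first event by $O(\lambda^2/\zeta^2)$. For the second, let $X$ be the sum of $z_iz_j$ over ordered pairs of distinct terms of $U_2$. Then $\EE X\le(\EE U_2)^2\le4\lambda^2$. Since every term is at most $(1-\delta/2)\zeta$, the second event implies $X\ge\delta\zeta^2/8$. Markov's inequality now proves \eqref{eq:gamma}.

\emph{Step 2: The size of $B_0$ is $k$ or $k+1$.} For $i\in B_0$, put
\[
u_i=1-x_i-(r-1)a=\zeta-(x_i-a),\qquad w_i=u_i-\frac a{10}+\eta\lambda .
\]
Let $K$ be the number of indices with $w_i>0$. Each of them has $f_i\ge\eta$, by Lemma~\ref{lem:small}. Eventually $w_i\le3\delta\zeta=\eta\zeta/4$ for all $i\in B_0$. By \eqref{eq:budget},
\begin{equation}\label{eq:w}
\sum_{i\in B_0}w_i\ge(b_0-T)\zeta+\eta\lambda b_0 .
\end{equation}
Combining these facts with \eqref{eq:star} and \eqref{eq:gamma}, we get
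\[
4(b_0-T)+4\eta\mu\le\eta K\le o(\mu)+(1+o(1))(b_0-k).
\]

Suppose that $b_0<k$ along a subsequence. Since $K\ge0$, the second inequality gives $1\le k-b_0=o(\mu)$. Then $T-b_0=o(\mu)$ as well, and the display gives $4\eta\mu\le o(\mu)$, which is impossible. So eventually $b_0\ge k$. Using $b_0-T>b_0-k-1$, we obtain
\[
(3-o(1))(b_0-k)+(4\eta-o(1))\mu<4 .
\]
Thus $b_0\in\{k,k+1\}$, and both $\mu$ and $K$ are bounded. In particular, $T\gamma_0\to0$.

\emph{Step 3: Passing to the $k$ fullest nodes.} Now let $B$ consist of the $k$ fullest nodes of $B_0$. We claim that $T\gamma\to0$. This is already known if $b_0=k$.

If $b_0=k+1$, let $j$ be the omitted node, which has the largest $w_j$. The right side of \eqref{eq:w} exceeds $\eta\lambda b_0$, so $K\ge1$ and $u_j>\eta\lambda(b_0/K-1)$. Let $V$ be the amount held by a random $(r-1)$-set outside $B_0$. Since $\EE|V-(r-1)a|\le3\lambda$,
\[
\PP[x_j+V\ge1]\le3\lambda/u_j\to0 .
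\]
Hence $\gamma\le\gamma_0+o(r/N)=o(1/T)$, as claimed.

Let $i$ be the least full node of $B$. With $b=k$, inequality \eqref{eq:star} gives
\begin{equation}\label{eq:fi}
f_i\le2T\gamma\to0 .
\end{equation}

\emph{Step 4: Every successful set meets $B$.} Suppose that $\gamma>0$ along a subsequence. Fix a successful $r$-set $S\subseteq R$, and let $a'$ be the mean of $x$ on $R\setminus S$. The nodes outside $S$ hold at most $T-1$ units, and those of $B$ are the fullest. So $a'\le(T-1)/(n-r)<1/r$. Apply \eqref{eq:budget} with $T'=T-1<k$. It gives
\[
1-x_i-(r-1)a'>\frac{(n-rT)a'}k\ge\frac{a'}{10}.
\]
By Lemma~\ref{lem:small}, node $i$ together with a random $(r-1)$-subset of $R\setminus S$ is unsuccessful with probability at least $\eta$.

Let $(S,S')$ be a uniformly random pair of disjoint $r$-subsets of $R$. Let $g(S')$ be the fraction of $(r-1)$-subsets of $S'$ that are unsuccessful together with $i$. Then $\EE g=f_i$ and $\EE g^2\le f_i$, and we have just shown that
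\[
\EE\big[\mathbf 1_{x(S)\ge1}\,g(S')\big]\ge\eta\gamma .
\]
On the orthogonal complement of the constants, the normalized adjacency operator of the Kneser graph has norm $r/(N-r)=O(1/T)$ \cite{Lovasz}. By \eqref{eq:fi},
\[
\eta\gamma\le\gamma f_i+O(1/T)\sqrt{\gamma f_i}\le o(\gamma)+O(T^{-1/2})\,\gamma ,
\]
a contradiction.

So eventually $\gamma=0$, and $\cS(x)$ is contained in the replication family of $B$. Since $|\cS(x)|\ge\Nr$, the two families are equal.
\end{IEEEproof}

\begin{thebibliography}{99}
\bibitem{LDH} D.~Leong, A.~G. Dimakis, and T.~Ho, ``Distributed storage allocations,'' \emph{IEEE Trans. Inf. Theory}, vol.~58, 2012; arXiv:1011.5287.
\bibitem{KR} K.~Kikuta and W.~Ruckle, ``Continuous accumulation games on discrete locations,'' \emph{Naval Res. Logist.}, vol.~49, pp.~60--77, 2002.
\bibitem{AFK} S.~Alpern, R.~Fokkink, and K.~Kikuta, ``On Ruckle's conjecture on accumulation games,'' \emph{SIAM J. Control Optim.}, vol.~48, pp.~5073--5083, 2010.
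\bibitem{Csoka} E.~Cs\'oka, ``Limit theory of discrete mathematics problems,'' arXiv:1505.06984, 2015.
\bibitem{Sardari} M.~Sardari, R.~Restrepo, F.~Fekri, and E.~Soljanin, ``Memory allocation in distributed storage networks,'' in \emph{Proc. IEEE ISIT}, 2010, pp.~1958--1962.
\bibitem{Alon} N.~Alon, P.~Frankl, H.~Huang, V.~R\"odl, A.~Ruci\'nski, and B.~Sudakov, ``Large matchings in uniform hypergraphs and the conjectures of Erd\H{o}s and Samuels,'' \emph{J. Combin. Theory Ser. A}, vol.~119, pp.~1200--1215, 2012.
\bibitem{Frankl} P.~Frankl, ``Improved bounds for Erd\H{o}s' matching conjecture,'' \emph{J. Combin. Theory Ser. A}, vol.~120, 2013.
\bibitem{FK} P.~Frankl and A.~Kupavskii, ``The Erd\H{o}s matching conjecture and concentration inequalities,'' \emph{J. Combin. Theory Ser. B}, vol.~157, 2022.
\bibitem{CLZ} M.~Cao, H.~Liu, and H.~Zhang, ``A near-optimal linear range for the Erd\H{o}s matching conjecture,'' arXiv:2608.19118, 2026.
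\bibitem{CSW} C.~Chi, S.~Sun, and Y.~Wang, ``A proof of the Erd\H{o}s matching conjecture for large matchings via sharp tail probability for sums of i.i.d.\ nonnegative random variables,'' arXiv:2610.16203, 2026.
\bibitem{WL} J.~Wen and B.~Lv, ``Counting nonnegative $k$-sums: The Manickam--Mikl\'os--Singhi conjecture and beyond,'' arXiv:2612.12625, 2026.
\bibitem{LMS} T.~{\L}uczak, K.~Mieczkowska, and M.~\v{S}ileikis, ``On maximal tail probability of sums of nonnegative, independent and identically distributed random variables,'' \emph{Statist. Probab. Lett.}, vol.~129, pp.~12--16, 2017.
\bibitem{Ling} Z.~Ling, ``On Samuels' conjecture,'' arXiv:2608.18392, 2026.
\bibitem{HN} Y.~Han and Z.~Nie, ``A sharp refinement of Samuels' inequality via cap moves,'' arXiv:2608.22816, 2026.
\bibitem{Hajek} J.~H\'ajek, ``Limiting distributions in simple random sampling from a finite population,'' \emph{Publ. Math. Inst. Hungar. Acad. Sci.}, vol.~5, 1960.
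\bibitem{Klass} M.~J. Klass, ``A method of approximating expectations of functions of sums of independent random variables,'' \emph{Ann. Probab.}, vol.~9, 1981.
\bibitem{Feige} U.~Feige, ``On sums of independent random variables with unbounded variance and estimating the average degree in a graph,'' \emph{SIAM J. Comput.}, vol.~35, pp.~964--984, 2006.
\bibitem{Kleitman} D.~J. Kleitman, ``Maximal number of subsets of a finite set no $k$ of which are pairwise disjoint,'' \emph{J. Combin. Theory}, vol.~5, 1968.
\bibitem{FC} L.~Fan and Y.~Chen, ``A proof of the Manickam--Mikl\'os--Singhi conjecture,'' arXiv:2611.41040, 2026. See also ``Proof of the MMS conjecture,'' arXiv:2612.08455, 2026.
\bibitem{Sato} K.~Sato, \emph{L\'evy Processes and Infinitely Divisible Distributions}. Cambridge Univ. Press, 1999.
\bibitem{Keevash} P.~Keevash, ``Shadows and intersections: Stability and new proofs,'' \emph{Adv. Math.}, vol.~218, 2008.
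\bibitem{Sampford} M.~R. Sampford, ``Some inequalities on Mill's ratio and related functions,'' \emph{Ann. Math. Statist.}, vol.~24, 1953.
\bibitem{Lovasz} L.~Lov\'asz, ``On the Shannon capacity of a graph,'' \emph{IEEE Trans. Inf. Theory}, vol.~25, pp.~1--7, 1979.
\end{thebibliography}

\end{document}
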